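\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\newtheorem{Rem}[Thm]{\indent Remark}
\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BB}{\mathbb{B}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Cusps and arithmetic subspaces of\\ non-arithmetic ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

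\noindent{\footnotesize Math.\ Subj.\ Class.\ numbers:
22 E 40 (11 G 15, 14 D 07, 32 G 20, 32 M 15).}

\setcounter{section}{-1}
\section{Introduction}

Let $\BB$ be the complex ball of dimension $n\ge 2$, and let
\[
X=\Gamma\backslash\BB
\]
be its quotient by a lattice $\Gamma$ of $\SU(1,n)$. The subject of this
paper is the extent to which a {\it non-arithmetic} $X$ can contain
arithmetic pieces.

In real hyperbolic space, Gromov and Piatetski-Shapiro (\cite{GPS})
assembled non-arithmetic lattices from arithmetic pieces in every dimension.
The classical non-arithmetic ball quotients have dimension two or three
(\cite{DM}, \cite{DPP}, \cite{De}). In order to find more, Hunt proposed the
following {\it hybrid construction} (see \cite{P}, \cite{PW}). Take two
orthogonal complex hyperplanes
\[
\BB_1\subset\BB\supset\BB_2\;,
\]
and groups $\Gamma_1,\Gamma_2\le\SU(1,n)$ acting on them as arithmetic
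lattices, such that $\Gamma_1\cap\Gamma_2$ acts as a lattice on
$\BB_1\cap\BB_2$. The hybrid is the group generated by $\Gamma_1$ and
$\Gamma_2$. Can it be a non-arithmetic lattice? For $n=2$ it can, by work of
Wells (\cite{W}; see also \cite{A}). For $n\ge3$ the question has, to our
knowledge, remained open.

We show that the answer is negative for all $n\ge3$. In fact (\ref{3D}), a
lattice admitting two distinct arithmetic hyperplanes which meet, at whatever
angle, is itself arithmetic.

In the presence of cusps much more is true, for all $n\ge 2$. Our second main
result (\ref{2C}) says that the trace field of $\Gamma$ is determined by any
two non-trivial unipotent elements of $\Gamma$ with different fixed points.
For instance, if $u$ and $u'$ are non-commuting unipotent transvections in
$\Gamma$, then
\[
\Gamma\mbox{ is arithmetic}\quad\Longleftrightarrow\quad\tr(uu')\in\BQ\;.
\]
It follows (\ref{2E}) that $X$ is arithmetic as soon as it contains a single
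non-compact arithmetic totally geodesic subspace of real dimension at least
two, for example a modular curve. Along the way we prove (\ref{1G}) that the
abelian varieties in the toroidal boundary of any ball quotient have complex
multiplication. We do not decide whether non-arithmetic lattices exist in
high dimension.

Bader, Fisher, Miller and Stover (\cite{BFMS}), and Baldi and Ullmo
(\cite{BU}) for complex subspaces, prove that $X$ is arithmetic if it contains
infinitely many maximal totally geodesic subspaces. Our criteria need only one
or two subspaces, at the price of assuming these to be arithmetic. We share
with \cite{BU} the use of the variations of Hodge structure carried by the
Galois conjugates of the standard representation of $\Gamma$. For the lattices
of \cite{DM}, these variations had been used by Kappes and M\"oller
(\cite{KM}) to define commensurability invariants.

In \cite{SW}, Schmutz Schaller and Wolfart apply the Schwarz lemma to bound
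the Galois conjugates of traces in those Fuchsian groups which admit a modular
embedding. For Veech groups, the trace field is generated by the trace of any
hyperbolic element (\cite{KS}). Theorem~\ref{2C} is of the same nature. The
difficulty in higher dimension is that a holomorphic map may be isometric on
one complex geodesic without being an isometry. We overcome it at the toroidal
boundary: on the complex geodesics ending at a cusp, the defect in the Schwarz
lemma has a limit, and we show that this limit is constant along the boundary
divisor. Theorem~\ref{3D} rests on the Schwarz lemma as well, except for one
configuration in dimension three. That one is excluded by \ref{2E} in the
non-compact case, and by Stokes' theorem in the compact case.

\medskip{\bf Notations and Conventions:}\quad
Hermitian forms are linear in the first variable. If $(U,h)$ is a
non-degenerate Hermitian space, then $\CD(U)$ is the complex manifold of its
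maximal positive definite subspaces. For $P\in\CD(U)$, let $C_P$ be the
involution which is $1$ on $P$ and $-1$ on $P^\perp$. The {\it Hodge metric}
at $P$ is the positive definite form
\[
(v,w)_P:=h(C_Pv,w)\;.
\]
We write $\|\cdot\|_P$ for the associated norms of vectors and of operators.

Throughout, $(V,h)$ has signature $(1,n)$ with $n\ge2$, and $\BB=\CD(V)$. The
{\it trace field} of a lattice is the field generated by the numbers
$\tr\Ad\gamma$. It does not change on passing to a subgroup of finite index
(\cite{DM}~12.2). The trace field of $\Gamma\le\SU(V)$ is denoted by $F$. For
$\sigma\in\Aut\BC$ and a complex representation $U$ of a group, we set
$U_\sigma:=U\otimes_{\BC,\sigma}\BC$, and use the same subscript for subspaces
and endomorphisms.

\section{Conjugate variations along the toroidal boundary}\label{1}

We first recall what is known about the local systems $V_\sigma$
(\ref{1A}--\ref{1C}). We then study them near a cusp. They have only two Hodge
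types (\ref{1E}), and their period maps become affine along the boundary
divisor (\ref{1F}). Complex multiplication on that divisor (\ref{1G}) is a
first consequence.\\

In this section, $\Gamma$ is assumed to be neat. Then $X$ is a smooth
quasi-projective variety (\cite{Mok}).

\begin{Thm}\label{1A}
(a) For every $\sigma\in\Aut\BC$, the local system $V_\sigma$ underlies a
polarized complex variation of Hodge structure on $X$.\\
(b) The traces of the elements of $\Gamma$ are algebraic integers.
\end{Thm}

This is known; see \cite{BU}~Thm.~1.3.1 and its proof. Indeed,
$H^1(\Gamma,\mathfrak{sl}(V))=0$ by \cite{We} and \cite{GR}, and this property
is preserved by $\sigma$. An irreducible rigid local system with trivial
determinant underlies a variation (\cite{Si}~Lemma~4.5 if $X$ is compact,
\cite{Mo}~Ch.~10 in general). Part (b) follows from \cite{EG}~Thm.~1.1.

We write $h_\sigma$ for the flat Hermitian form polarizing $V_\sigma$. The
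next two statements concern a group $\Delta$ acting unitarily on a Hermitian
space $U$ of signature $(1,k)$, $k\ge2$, whose image in $\PU(U)$ is a lattice,
with trace field $F_\Delta$.

\begin{Lem}\label{1B}
If $\sigma$ is the identity on $F_\Delta$, then $U_\sigma$ is isomorphic to
$U\otimes\chi$ or to $U^*\otimes\chi$, for some character $\chi$ of $\Delta$.
\end{Lem}

\begin{Proof}
By Borel density, the Zariski closure of $\Delta$ in
$\PGL(U)\times\PGL(U_\sigma)$ surjects onto both factors. It is not the whole
product, since the two adjoint characters agree on it. The factors being
simple, it is the graph of an isomorphism. Every automorphism of
$\PGL_{k+1}$ is inner, up to the inverse transpose.
\end{Proof}

We shall use the usual criterion for arithmeticity (\cite{DM}~12.2):

\begin{Prop}\label{1C}
The image of $\Delta$ is arithmetic if and only if its adjoint traces are
algebraic integers, and the image of $\Delta$ in $\PGL(U_\sigma)$ is
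relatively compact for every $\sigma$ which is not the identity on
$F_\Delta$.
\end{Prop}

A non-trivial unipotent element is unbounded in every $\PGL(V_\sigma)$. In view
of \ref{1A}~(b), a non-uniform $\Gamma$ is therefore arithmetic if and only if
$F=\BQ$.\\

Now let $(U,h)$ be any indefinite non-degenerate Hermitian space, and $e\ne0$
an isotropic vector. Choose an isotropic $e'$ with $h(e',e)=1$, and an
orthogonal decomposition
\[
W:=\{e,e'\}^\perp=W^+\oplus W^-
\]
into a positive and a negative subspace. Denote by $|\cdot|$ the norms given
by $\pm h$ on $W^\pm$ and on their duals. The subspace $\BC e\oplus W^-$ is
negative semi-definite. Hence any $P\in\CD(U)$ is a graph over
$\BC e'\oplus W^+$, that is, it is spanned by vectors
\[
e'+b+te\qquad\mbox{and}\qquad w+Sw+\beta(w)\,e\quad(w\in W^+)\;.
\]
Here $t\in\BC$, $b\in W^-$, $\beta\in(W^+)^*$, and $S:W^+\to W^-$ has norm
less than one. These are holomorphic coordinates on $\CD(U)$. The graph of $S$
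is the image of $P\cap e^\perp$ in $e^\perp/\BC e\cong W$.

\begin{Lem}\label{1D}
(a) We have $\|e\|_P^{-2}=\re t-R(b,\beta,S)$, where $R$ is a continuous
function satisfying
\[
R(b,\beta,S)\ge{\textstyle\frac12}\max(|b|^2,|\beta|^2)\;,\qquad
R(b,\beta,0)={\textstyle\frac12}(|b|^2+|\beta|^2)\;.
\]
(b) The function $P\mapsto\|e\|_P^{-2}$ is plurisuperharmonic on $\CD(U)$.
\end{Lem}

\begin{Proof}
(a) Let $e_+$ be the orthogonal projection of $e$ to $P$. As $e$ is isotropic,
$\|e\|_P^2=2h(e_+,e_+)$. By the Cauchy--Schwarz inequality in $P$,
\[
\|e\|_P^{-2}=\min\left\{{\textstyle\frac12}h(v,v)\;\big|\;v\in P,\
h(v,e)=1\right\}\;.
\]
The vectors $v$ in question are the sums of the first spanning vector and one
of the second kind. Thus the formula holds with
\[
R(b,\beta,S)=\max_{w\in W^+}\left({\textstyle\frac12}|b+Sw|^2
-{\textstyle\frac12}|w|^2-\re\beta(w)\right)\;.
\]
The quadratic part is negative definite, so $R$ is continuous. The two lower
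bounds are obtained by setting $w=0$, and by dropping the first term.

(b) Fix $P_0$. Take $e'$ proportional to $C_{P_0}e$, and let $W^\pm$ be the
eigenspaces of $C_{P_0}$ on $W$. Then $b$, $\beta$ and $S$ vanish at $P_0$. By
(a), our function is bounded above by the pluriharmonic function $\re t$, with
equality at $P_0$.
\end{Proof}

Assume that $X$ is not compact, and fix a cusp, given by an isotropic line
$\BC e\subset V$. Its stabilizer $\Gamma_\infty$ is a lattice in the
Heisenberg group. After scaling $e$, the center of $\Gamma_\infty$ is
generated by $\exp N$, where
\[
N=i\,h(\,\cdot\,,e)\,e\;.
\]
Choose $e'$ and $W$ as above. An element $\gamma\in\Gamma_\infty$ fixes $e$,
and there is a vector $v(\gamma)\in W$ such that
\begin{equation}\label{heis}
\gamma e'\in e'+v(\gamma)+\BC e\;,\qquad
\gamma w=w-h(w,v(\gamma))\,e\quad(w\in W)\;.
\end{equation}
The map $v$ identifies the quotient $\Lambda$ of $\Gamma_\infty$ by its center
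with a lattice in $W$. In particular, the only vectors of $e^\perp$ fixed by
$\Gamma_\infty$ are the multiples of $e$.

For $V$ we have $W^+=0$, and $\BB$ is the set of pairs $(t,b)$ at which
\[
y:=\|e\|^{-2}=\re t-{\textstyle\frac12}|b|^2
\]
is positive. The element $\exp N$ acts by $t\mapsto t+i$. Setting
$q:=\exp(-2\pi t)$ identifies the quotient of $\BB$ by $\exp N$ with the
complement of $\{q=0\}$ in
\[
\Omega:=\left\{(q,b)\in\BC\times W\;\big|\;|q|<\exp(-\pi|b|^2)\right\}\;.
\]
The quotient of $\{q=0\}$ by $\Lambda$ is the abelian variety
\[
A:=W/v(\Lambda)\;,
\]
which is the divisor over our cusp in the toroidal compactification of $X$
(\cite{Mok}).

Fix $\sigma\in\Aut\BC$. The endomorphism $N_\sigma$ is nilpotent of rank one,
and skew-Hermitian for $h_\sigma$. Hence
\[
N_\sigma=\pm\, i\,h_\sigma(\,\cdot\,,e_\sigma)\,e_\sigma
\]
for an isotropic vector $e_\sigma$. It spans $(\BC e)_\sigma$, and
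$e_\sigma^\perp=\ker N_\sigma=(e^\perp)_\sigma$.

\begin{Prop}\label{1E}
After renumbering, the variation $V_\sigma$ has only the Hodge types $(1,0)$
and $(0,1)$.
\end{Prop}

\begin{Proof}
Give $V_\sigma$ weight one, and let $\mathcal F^\bullet$ be its Hodge
filtration. We apply \cite{Sch}~(4.12) and (6.16) to the real variation
$V_\sigma\oplus\overline{V_\sigma}$ (see \cite{CKS} for real coefficients).
They say that $\exp(itN_\sigma)\mathcal F^\bullet(t,b)$ extends
holomorphically to $\Omega$, and that its value $\mathcal F^\bullet_\infty(b)$
at $q=0$ defines a polarized mixed Hodge structure with weight filtration
\[
\BC e_\sigma\subset e_\sigma^\perp\subset V_\sigma\;,
\]
in weights $0$, $1$ and $2$. Griffiths transversality in the variable $b$
persists in the limit. Renumber so that $\BC e_\sigma$ has type $(0,0)$. Then
$V_\sigma/e_\sigma^\perp$ has type $(1,1)$.

The quotient $e_\sigma^\perp/\BC e_\sigma$ carries a polarized variation on
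$A$ with trivial monodromy. By the theorem of the fixed part, it is constant.
Let $w$ lie in the step $\mathcal F^2$ of this quotient. For each $b$, it has
a unique lift
\[
\tilde w(b)\in\mathcal F^2_\infty(b)\subset e_\sigma^\perp\;.
\]
The derivatives of $\tilde w$ lie in
$\BC e_\sigma\cap\mathcal F^1_\infty=0$, so $\tilde w$ is constant. The
filtration $\mathcal F^\bullet_\infty$ is $\Gamma_\infty$-equivariant up to
the action of $\exp(\BC N_\sigma)$, which is trivial on $e_\sigma^\perp$.
Therefore $\tilde w$ is fixed by $\Gamma_\infty$. It follows that
$\tilde w\in\BC e_\sigma$, and $w=0$.

Thus $\mathcal F^2_\infty=0$, and hence $\mathcal F^2=0$. The same argument
applies to $\overline{V_\sigma}$.
\end{Proof}

The argument just given is a simple instance of the principle that the
monodromy of a unipotent variation respects Hodge types (\cite{HZ}).

Choose the sign of $h_\sigma$ so that $\mathcal F^1$ is positive. The period
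map is then a $\Gamma$-equivariant holomorphic map
\[
f:\BB\longrightarrow\CD(V_\sigma)\;.
\]
Choose $e'_\sigma$ and $W_\sigma=W_\sigma^+\oplus W_\sigma^-$ in $V_\sigma$,
and denote the coordinates of $f$ by $t_\sigma$, $b_\sigma$, $\beta_\sigma$
and $S_\sigma$. The action of $\Gamma_\infty$ on $V_\sigma$ again has the form
(\ref{heis}), with vectors
$v_\sigma(\gamma)=v_\sigma^+(\gamma)+v_\sigma^-(\gamma)$. Set
\[
y_\sigma(x):=\|e_\sigma\|^{-2}_{f(x)}\qquad(x\in\BB)\;.
\]

\begin{Prop}\label{1F}
(a) The function $y_\sigma-y$ extends continuously to $\Omega$, and is
constant on $\{q=0\}$.\\
(b) For a suitable choice of $W_\sigma^\pm$, there are $\BC$-linear maps
$B:W\to W_\sigma^-$ and $B':W\to(W_\sigma^+)^*$ such that for all
$\gamma\in\Gamma_\infty$,
\[
v^-_\sigma(\gamma)=Bv(\gamma)\;,\qquad
-h_\sigma(\,\cdot\,,v_\sigma^+(\gamma))=B'v(\gamma)\;,
\]
\[
|v_\sigma^+(\gamma)|^2+|v_\sigma^-(\gamma)|^2=|v(\gamma)|^2\;.
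\]
\end{Prop}

\begin{Proof}
The element $\exp N$ adds $\pm i$ to $t_\sigma$ and fixes the other
coordinates. By \ref{1D}~(a), $\re t_\sigma>0$. So $\exp(-2\pi t_\sigma)$ is
bounded, and extends holomorphically to $\Omega$. On each disc $b=$ const.\ it
has no zero away from $q=0$, and winding number $\pm1$ around that point. The
sign must be $+$, and $t_\sigma-t$ extends holomorphically to $\Omega$.

By \ref{1D}~(a) again, $|b_\sigma|^2$ and $|\beta_\sigma|^2$ are at most
$2\re t_\sigma$, which grows logarithmically in $q$. Hence $b_\sigma$ and
$\beta_\sigma$ extend holomorphically. So does the bounded function
$S_\sigma$, and its values still have norm less than one, by the maximum
principle.

The function $S_\sigma$ is $\Gamma_\infty$-invariant. Its restriction to
$\{q=0\}$ descends to $A$, and is therefore constant. Replacing $W_\sigma^+$
by the graph of this constant, we may assume that $S_\sigma=0$ on $\{q=0\}$.
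There, $\gamma$ acts by
\[
b\mapsto b+v(\gamma)\;,\qquad
b_\sigma\mapsto b_\sigma+v_\sigma^-(\gamma)\;,\qquad
\beta_\sigma\mapsto\beta_\sigma-h_\sigma(\,\cdot\,,v_\sigma^+(\gamma))\;.
\]
The derivatives of $b_\sigma$ and $\beta_\sigma$ with respect to $b$ thus
descend to $A$. So $b_\sigma$ and $\beta_\sigma$ are affine functions of $b$
on $\{q=0\}$. Let $B$ and $B'$ be their linear parts. This gives the first two
formulae in (b).

Lemma~\ref{1D}~(a) now shows that $y_\sigma-y$ is continuous on $\Omega$, and
that on $\{q=0\}$ it equals
\[
\re(t_\sigma-t)+{\textstyle\frac12}
\left(|b|^2-|b_\sigma|^2-|\beta_\sigma|^2\right)\;.
\]
This is a function on the compact torus $A$, whose Levi form is the constant
form $\frac12(|\xi|^2-|B\xi|^2-|B'\xi|^2)$. Looking at a maximum and at a
minimum of the function, we see that this form vanishes. That is the last
formula in (b). The function is then pluriharmonic on $A$, hence constant.
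\end{Proof}

\begin{Thm}\label{1G}
The abelian variety $A$ has complex multiplication.
\end{Thm}

\begin{Proof}
Extend $v$ and $v^\dagger:\gamma\mapsto h(\,\cdot\,,v(\gamma))$ to
$\BC$-linear maps from $\Lambda_\BC:=\Lambda\otimes_\BZ\BC$ to $W$ and to
$W^*$. Their kernels $K$ and $\overline K$ form the Hodge decomposition of
$\Lambda_\BC=H_1(A,\BC)$. Up to scalars, $v(\gamma)$ and $v^\dagger(\gamma)$
are the maps
\[
V/e^\perp\longrightarrow e^\perp/\BC e\longrightarrow\BC e
\]
induced by $\gamma-1$. Therefore the kernels of $v_\sigma$ and
$v_\sigma^\dagger$ are $\sigma(K)$ and $\sigma(\overline K)$, and these two
maps give an isomorphism
\[
\Lambda_\BC\cong W_\sigma^+\oplus W_\sigma^-\oplus(W_\sigma^+)^*\oplus
(W_\sigma^-)^*\;.
\]
Complex conjugation exchanges $W_\sigma^\pm$ and $(W_\sigma^\pm)^*$. By
\ref{1F}~(b), the second and third components vanish on $K$. Comparing
dimensions, we find
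\[
K=W_\sigma^+\oplus(W_\sigma^-)^*\;,\qquad
\overline K=W_\sigma^-\oplus(W_\sigma^+)^*\;,
\]
while
\[
\sigma(K)=(W_\sigma^+)^*\oplus(W_\sigma^-)^*\;,\qquad
\sigma(\overline K)=W_\sigma^+\oplus W_\sigma^-\;.
\]
So the projector $\pi$ onto $K$ along $\overline K$ commutes with
$\sigma(\pi)$. As $\sigma$ is arbitrary, the conjugates of $\pi$ commute with
each other. The algebra they generate is commutative and stable under
$\Aut\BC$, hence defined over $\BQ$. Its group of units contains the
Mumford--Tate group of $A$, which is therefore a torus.
\end{Proof}

\section{Traces of unipotent elements}\label{2}

The main result of this section is Theorem~\ref{2C}. We deduce from
\ref{1F} that every non-trivial conjugation strictly decreases the Hodge norms
attached to unipotent elements, at all points of $\BB$ (\ref{2A}, \ref{2B}).
These inequalities are then evaluated on the geodesic joining two cusps.\\

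For the next two statements we keep the notation of Section~\ref{1}.

\begin{Prop}\label{2A}
If $\sigma$ is not the identity on $F$, then $y_\sigma>y$ on all of $\BB$.
\end{Prop}

\begin{Proof}
Consider $c:=y_\sigma-y$ on a disc $b=$ const.\ in $\Omega$. Away from the
center, $y$ is harmonic, and $y_\sigma$ is superharmonic by \ref{1D}~(b).
Being continuous, $c$ is superharmonic on the whole disc. Towards the boundary
circle, $y$ tends to zero and $y_\sigma$ is positive. By the minimum
principle, either $c>0$ on the whole disc, or $c=0$ on the whole disc. By
\ref{1F}~(a), the value at the center does not depend on $b$. Hence the same
alternative holds for all the discs.

Suppose that $c=0$ everywhere. Define $\Gamma$-equivariant linear maps from
$\mathfrak{sl}(V)$ and from $\mathfrak{sl}(V_\sigma)$ to the space of
functions on $\BB$ by
\[
\Phi(Y)(x):=\tr(C_xY)\;,\qquad\Phi_\sigma(Y)(x):=\tr(C_{f(x)}Y)\;.
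\]
Then $\Phi(N)=i/y=i/y_\sigma=\Phi_\sigma(N_\sigma)$. Both representations are
irreducible, by Borel density, and their images have a non-zero element in
common. So they are isomorphic. This means that $\sigma$ fixes all adjoint
traces, contrary to our assumption.
\end{Proof}

For a unipotent element $u\ne1$ of $\SU(V)$, denote by $\nu(u)$ the last
non-zero power of $u-1$. It equals $\log u$ or $(\log u)^2$, and it is a
multiple of $h(\,\cdot\,,e)\,e$, where $\BC e$ is the isotropic line fixed by
$u$.

\begin{Cor}\label{2B}
If $\sigma$ is not the identity on $F$, then
\[
\|\nu(u)_\sigma\|_{f(x)}<\|\nu(u)\|_x
\]
for all unipotent $u\ne1$ in $\Gamma$ and all $x\in\BB$.
\end{Cor}

\begin{Proof}
The element $u$ fixes a cusp, so we may assume that $u\in\Gamma_\infty$. Note
that the Hodge metric does not depend on the numbering of the Hodge types,
hence not on the cusp used in \ref{1E}. The operators $h(\,\cdot\,,e)\,e$ and
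$h_\sigma(\,\cdot\,,e_\sigma)\,e_\sigma$ have norms $1/y$ and $1/y_\sigma$. If
$u$ is central, then $\nu(u)$ is an integral multiple of $N$, and \ref{2A}
gives the claim. Otherwise, (\ref{heis}) shows that
\[
\nu(u)=-h(v,v)\,h(\,\cdot\,,e)\,e\;,\qquad
\nu(u)_\sigma=-h_\sigma(v_\sigma,v_\sigma)\,
h_\sigma(\,\cdot\,,e_\sigma)\,e_\sigma\;,
\]
with $v=v(u)\ne0$ and $v_\sigma=v_\sigma(u)$. By \ref{1F}~(b),
\[
|h_\sigma(v_\sigma,v_\sigma)|\le|v_\sigma^+|^2+|v_\sigma^-|^2=|h(v,v)|\;,
\]
and we conclude by \ref{2A} again.
\end{Proof}

From now on, $\Gamma$ need not be neat.

\begin{Thm}\label{2C}
Let $\Gamma$ be a lattice in $\SU(1,n)$, $n\ge2$, with trace field $F$. Let
$u,u'\in\Gamma$ be non-trivial unipotent elements with different fixed points,
and set
\[
T:=\left(\tr\big(\nu(u)\,\nu(u')\big)\right)^2\;.
\]
Then $F=\BQ(T)$, and $T$ is an algebraic integer all of whose other conjugates
have absolute value less than $|T|$. In particular, $\Gamma$ is arithmetic if
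and only if $T\in\BQ$.
\end{Thm}

\begin{Proof}
Every element of $\Gamma$ has a power in a neat subgroup of finite index. By
\ref{1A}~(b), all eigenvalues of elements of $\Gamma$ are algebraic integers,
and hence so is $T$. Replacing $u$ and $u'$ by powers multiplies $T$ by a
non-zero integer. For the remaining claims, we may therefore assume that
$\Gamma$ is neat.

If $\sigma$ is the identity on $F$, then \ref{1B} shows that the pair
$(\log u,\log u')_\sigma$ is isomorphic to the pair $(\log u,\log u')$ or to
its negative transpose. So $\sigma(T)=T$.

Now assume that $\sigma$ is not the identity on $F$. Write
\[
\nu(u)=\mu\,h(\,\cdot\,,e)\,e\;,\qquad
\nu(u')=\mu'\,h(\,\cdot\,,e')\,e'\;.
\]
The isotropic vectors $e$ and $e'$ are not proportional, so we may assume that
$h(e',e)=1$. Let $x\in\BB$ be the line spanned by $e+e'$. Then $C_x$ exchanges
$e$ and $e'$, and $\|e\|_x=\|e'\|_x=1$. Hence
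\[
\left|\tr\big(\nu(u)\nu(u')\big)\right|=|\mu\mu'|
=\|\nu(u)\|_x\,\|\nu(u')\|_x\;.
\]
On the other hand, since the operators have rank one,
\[
\left|\tr\big(\nu(u)_\sigma\nu(u')_\sigma\big)\right|
\le\|\nu(u)_\sigma\|_{f(x)}\,\|\nu(u')_\sigma\|_{f(x)}\;.
\]
By \ref{2B}, we get $|\sigma(T)|<|T|$.

Thus $\sigma$ fixes $T$ if and only if it is the identity on $F$, which proves
$F=\BQ(T)$. The last claim follows from the remark after \ref{1C}.
\end{Proof}

If $u$ and $u'$ are transvections, then
$\tr(uu')=n+1+\tr(\nu(u)\nu(u'))$, and the same proof shows that
$F=\BQ(\tr(uu'))$. This is the statement given in the introduction.

The number $T$ does not refer to the lattice. Hence:

\begin{Cor}\label{2D}
Let two lattices in $\SU(1,n)$, $n\ge2$, have a common non-elementary subgroup
containing a non-trivial unipotent element. Then they have the same trace
field. If one of them is arithmetic, then so is the other.
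\end{Cor}

Call a complete totally geodesic subspace $\BB'\subset\BB$ of real dimension
at least two {\it arithmetic} if its stabilizer in $\Gamma$ acts on it as an
arithmetic lattice. Call it {\it cocompact} if that action is cocompact. Both
notions depend only on the commensurability class of $\Gamma$.

\begin{Cor}\label{2E}
If $\Gamma$ admits an arithmetic subspace which is not cocompact, then
$\Gamma$ is arithmetic.
\end{Cor}

\begin{Proof}
The subspace is a real or a complex hyperbolic space, and its points span a
subspace $V'\subset V$ of signature $(1,k)$. Its stabilizer contains parabolic
elements with different fixed points. Suitable powers $u$ and $u'$ of these
are unipotent. They act trivially on the definite space $(V')^\perp$.

A non-uniform arithmetic lattice in real or complex hyperbolic space is
commensurable with the group of units of a rational quadratic form, or of a
Hermitian form over an imaginary quadratic field (see \cite{WM}~Ch.~18). So
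there is a basis of $V'$ in which $u$ and $u'$ have entries in $\BQ$, or in an
imaginary quadratic field. The number $T$ lies in that field, and it is real
because it lies in $F$. Hence $T\in\BQ$.
\end{Proof}

\begin{Rem}\label{2F}
{\rm In particular, a ball quotient containing a totally geodesic
thrice-punctured sphere is arithmetic. The real hyperbolic analogues of
\ref{2D} and \ref{2E} are false, as the non-compact examples of \cite{GPS}
show.}
\end{Rem}

\section{Arithmetic hyperplanes}\label{3}

We now turn to hybrids; the main result is Theorem~\ref{3D}. On an arithmetic
hyperplane, the period map of $V_\sigma$ is either constant or an isometry
(\ref{3A}). For two hyperplanes which meet, this leaves only one
configuration in which $\Gamma$ could fail to be arithmetic (\ref{3B}). It is
ruled out by a computation to second order along the intersection
(\ref{3C}).\\

Let $n\ge3$, and let $\Gamma$ be a neat lattice, uniform or not. Fix two
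distinct arithmetic complex hyperplanes $\BB_1$ and $\BB_2$ with non-empty
intersection $\BB_0$. Then $\BB_0$ has dimension $n-2\ge1$. For $i=1,2$, write
$\Gamma_i$ for the stabilizer of $\BB_i$ in $\Gamma$, and
\[
V=V_i\oplus L_i
\]
for the orthogonal decomposition with $\BB_i=\CD(V_i)$. Set
$V_0:=V_1\cap V_2$ and $\Gamma_0:=\Gamma_1\cap\Gamma_2$. Fix
$\sigma\in\Aut\BC$.

We shall use \cite{D}~Prop.~1.13. It says that on a smooth quasi-projective
variety, the isotypic components of a polarized complex variation are
sub-variations, and that an irreducible local system underlies at most one
such variation, up to renumbering.

\begin{Lem}\label{3A}
Over $\BB_i$, the variation $V_\sigma$ is the orthogonal sum of the
sub-variations $V_{i,\sigma}$ and $L_{i,\sigma}$. One of the following holds.
\begin{itemize}
\item[(U)] $V_{i,\sigma}$ has a single Hodge type.
\item[(T)] $V_{i,\sigma}$ has two adjacent Hodge types, with Hodge numbers
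$(1,n-1)$ or $(n-1,1)$, and its period map is an isomorphism of $\BB_i$ onto
the corresponding ball.
\end{itemize}
\end{Lem}

\begin{Proof}
The two summands are irreducible representations of $\Gamma_i$ of different
dimensions. So they are sub-variations, and each is the only invariant
complement of the other. In particular, they are orthogonal, and the
determinant of $V_{i,\sigma}$ is unitary.

If $\sigma$ is not the identity on the trace field of $\Gamma_i$, then
$V_{i,\sigma}$ is unitary by \ref{1C}, and we are in case (U). Otherwise,
\ref{1B} identifies $V_{i,\sigma}$ with the twist of $V_i$ or $V_i^*$ by a
character, which must be unitary. By uniqueness, the variation is then the
twist of the tautological one or of its dual, and we are in case (T).
\end{Proof}

\begin{Lem}\label{3B}
One of the following holds.
\begin{itemize}
\item[(i)] $V_\sigma$ is unitary.
\item[(ii)] $\sigma$ is the identity on $F$.
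\item[(iii)] $n=3$, both hyperplanes are of type (T), and $V_\sigma$ has two
adjacent Hodge types with Hodge numbers $(2,2)$. Up to exchanging the indices,
$V_{1,\sigma}$ and $V_{2,\sigma}$ have Hodge numbers $(1,2)$ and $(2,1)$.
\end{itemize}
\end{Lem}

\begin{Proof}
The period map of $V_\sigma$ is constant on $\BB_i$ in case (U), and injective
on $\BB_i$ in case (T). As $\dim\BB_0\ge1$, the two hyperplanes are of the
same type. We compare Hodge types at a point $x\in\BB_0$, using
$V_\sigma=V_{1,\sigma}+V_{2,\sigma}$.

In case (U), the two summands have the same Hodge type, since their
intersection is not zero. This gives (i).

Assume we are in case (T). Over $\BB_0$, the sub-variation
$L_{1,\sigma}+L_{2,\sigma}$ is constant. So its orthogonal complement
$V_{0,\sigma}$ is not constant, and has at least two Hodge types. Hence
$V_{1,\sigma}$, $V_{2,\sigma}$ and $V_\sigma$ all have the same two types. We
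normalize $h_\sigma$ as in Section~\ref{1}, and get an equivariant holomorphic
period map $f:\BB\to\CD(V_\sigma)$.

If $V_{1,\sigma}$ and $V_{2,\sigma}$ have different Hodge numbers, then those
of $V_{0,\sigma}$ are $(1,1)$. So $n-1=2$, and we are in case (iii).

If they have the same Hodge numbers, then their one-dimensional Hodge
components both lie in $V_{0,\sigma}$, and coincide. Thus $\CD(V_\sigma)$ is a
ball of dimension $n$, and $f$ maps each $\BB_i$ isometrically onto a
hyperplane. Identify both balls with the unit ball in such a way that $x$ and
$f(x)$ become the origin. By the Schwarz lemma, the Hermitian form
$|\xi|^2-|df_x(\xi)|^2$ is positive semi-definite. Its null space contains the
tangent spaces of $\BB_1$ and $\BB_2$, so the form is zero, and $df_x$ is
unitary. By Cartan's uniqueness theorem (\cite{R}~Thm.~2.1.1), $f$ is linear,
hence biholomorphic. It therefore identifies the adjoint representations of
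$\Gamma$ on the Lie algebras of the two automorphism groups. This gives (ii).
\end{Proof}

Case (iii) is the one which would arise from two arithmetic surfaces defined
over different CM fields, with $\sigma$ fixing one field and conjugating the
other. The Schwarz lemma does not exclude it.

\begin{Prop}\label{3C}
If $\BB_1$ and $\BB_2$ are cocompact, then case (iii) does not occur.
\end{Prop}

\begin{Proof}
Assume that it does. Over $\BB_0$, the line $L_{1,\sigma}$ lies in the
positive Hodge component and $L_{2,\sigma}$ in the negative one. So
$L_{2,\sigma}\subset L_{1,\sigma}^\perp=V_{1,\sigma}$. Hence $L_2\subset V_1$,
and the two hyperplanes are orthogonal. Identify $\BB$ with the unit ball,
with coordinates $(z,z_1,z_2)$, in such a way that
\[
\BB_1=\{z_2=0\}\;,\qquad\BB_2=\{z_1=0\}\;.
\]
Choose orthonormal bases $p_1,p_2$ of $f(0)$ and $m_1,m_2$ of $f(0)^\perp$,
with $p_2\in L_{1,\sigma}$ and $m_2\in L_{2,\sigma}$. Write $f$ as the graph
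of a holomorphic family of $2\times2$ matrices $Z:f(0)\to f(0)^\perp$.

On $\BB_1$ the second column of $Z$ vanishes, and on $\BB_2$ the second row
does. By (T), the remaining column or row is an automorphism of the
two-dimensional ball. It fixes the origin, so it is unitary, and it preserves
the first axis. After multiplying the basis vectors by scalars of absolute
value one, we obtain
\[
Z=\begin{pmatrix}z&z_2\\ z_1&0\end{pmatrix}+z_1z_2\,Z'
\]
with $Z'$ holomorphic on $\BB$.

Consider the Hodge inner product $\varphi:=(p_2,m_2)_f$, as a function on
$\BB$. The orthogonal projection of $p_2$ to the graph of $Z$ is $a+Za$, where
$a=(1-Z^*Z)^{-1}p_2$. Therefore
\[
\varphi=-2\left[Z(1-Z^*Z)^{-1}\right]_{22}
=-2\left[Z+ZZ^*Z+\cdots\right]_{22}\;.
\]
Up to terms of order three in $z_1$, $z_2$ and their conjugates, this equals
$-2\,\psi(z)\,z_1z_2$, where
\[
\psi(z):=Z'_{22}(z,0,0)+\frac{\bar z}{1-|z|^2}\;.
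\]

Let $\gamma\in\Gamma_0$. It multiplies $p_2$ and $m_2$ by scalars, so
$\varphi\circ\gamma$ is a constant multiple of $\varphi$. It acts on $z$ by a
M\"obius transformation, and multiplies $z_1z_2$ by a constant multiple of the
derivative of this transformation. Hence the form $\eta:=\psi\,dz$ on $\BB_0$
satisfies $\gamma^*\eta=\chi(\gamma)\,\eta$ for some constant $\chi(\gamma)$.
But
\[
d\eta=\frac{d\bar z\wedge dz}{(1-|z|^2)^2}
\]
is a non-zero multiple of the invariant area form. So $\chi(\gamma)=1$, and
the area form of $\Gamma_0\backslash\BB_0$ is exact.

This curve is a connected component of the fibre product over $X$ of the
compact manifolds $\Gamma_1\backslash\BB_1$ and $\Gamma_2\backslash\BB_2$. So
it is compact, and we have contradicted Stokes' theorem.
\end{Proof}

\begin{Thm}\label{3D}
Let $\Gamma$ be a lattice in $\SU(1,n)$, $n\ge3$. If two distinct arithmetic
complex hyperplanes meet in $\BB$, then $\Gamma$ is arithmetic.
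\end{Thm}

\begin{Proof}
We may assume that $\Gamma$ is neat. If one of the hyperplanes is not
cocompact, apply \ref{2E}. Otherwise, \ref{3B} and \ref{3C} show that
$V_\sigma$ is unitary whenever $\sigma$ is not the identity on $F$. By
\ref{1A}~(b) and \ref{1C}, the lattice is arithmetic.
\end{Proof}

Together with \ref{2E}, this says that in a non-arithmetic complex hyperbolic
manifold of finite volume and dimension at least three, the arithmetic totally
geodesic hypersurfaces are compact, embedded and pairwise disjoint. It also
answers the question on hybrids:

\begin{Cor}\label{3E}
Let $\Gamma_1,\Gamma_2\le\SU(1,n)$ act as arithmetic lattices on two distinct
complex hyperplanes which meet in $\BB$. Assume that $n\ge3$, or that $n=2$
and one of the two lattices is non-uniform. Then every lattice of $\SU(1,n)$
containing $\Gamma_1$ and $\Gamma_2$ is arithmetic. In particular, their
hybrid is never a non-arithmetic lattice.
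\end{Cor}

\begin{Proof}
The stabilizer of the $i$-th hyperplane in such a lattice acts discretely on
it, and contains $\Gamma_i$. So both hyperplanes are arithmetic, and \ref{3D}
or \ref{2E} applies.
\end{Proof}

\begin{Rem}\label{3F}
{\rm (a) The examples of \cite{W} show that \ref{3D} fails for $n=2$.\\
(b) One arithmetic hyperplane is not enough in \ref{3D}, and \ref{2E} fails
for cocompact subspaces. Indeed, the three-dimensional lattice of \cite{DM}
with weights $\frac1{12}(3,3,3,3,5,7)$ is non-arithmetic. The collision of two
points of weights $\frac3{12}$ and $\frac7{12}$ defines a hyperplane whose
lattice has weights $\frac1{12}(3,3,3,5,10)$, and is cocompact and
arithmetic.}
\end{Rem}

\end{document}
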